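\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremintro}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}_0}
\newcommand{\del}{\partial}
\newcommand{\gd}{\gamma d}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\title[$L^2$ holomorphic $2$-forms and Koll\'ar's conjecture]{On $L^2$ holomorphic $2$-forms and Koll\'ar's conjecture for threefolds}
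\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{K\"ahler manifold, generically large fundamental group, $L^2$ holomorphic form, Hodge-Riemann relations}
\subjclass[2020]{Primary: 32J27; Secondary: 14F35, 32W20, 53C55}

\begin{document}

\begin{abstract}
We study square integrable holomorphic forms on the universal cover of a compact K\"ahler manifold. We first use the Hodge-Riemann positivity of such forms, together with a Monge-Amp\`ere equation, to construct plurisubharmonic functions on the cover. We then prove that a non-zero $L^2$ holomorphic $2$-form forces the cover to be swept out by compact subvarieties of codimension at most two, extending a theorem of Gromov on $1$-forms. As a consequence, Koll\'ar's conjecture holds in dimension three: every compact K\"ahler threefold with generically large fundamental group satisfies $\chi(X,K_X)\ge0$.
\end{abstract}

\maketitle

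\section{Introduction}

The size of the fundamental group of a compact K\"ahler manifold is expected to control the sign of its holomorphic Euler characteristic. Let $X$ be a compact connected K\"ahler manifold of complex dimension $n$, with universal cover $Y$ and fundamental group $\Gam$.%
\def\Gam{\Gamma}
By results of Campana \cite{Ca94} and Koll\'ar \cite{Ko93}, the largest compact subvariety through a very general point of $Y$ has a well defined codimension $\gd(X)$, the \emph{$\Gamma$-dimension} of $X$. The fundamental group is called \emph{generically large} if $\gd(X)=n$. Koll\'ar conjectured \cite[Conj.~18.12.1]{Ko95} that a projective manifold with generically large fundamental group satisfies
$$
\chi(X,K_X)\ge0.
$$

For surfaces this follows from the classification. In higher dimension it is known for manifolds of maximal Albanese dimension \cite{GL}, for K\"ahler hyperbolic manifolds \cite{Gr91} and, more generally, when the K\"ahler form has a primitive of linear growth on $Y$ \cite{CX,JZ}. Deng and Wang \cite{DW} proved the conjecture when $\Gamma$ is linear; see also the survey \cite{De}. For projective threefolds with $K_X$ nef it follows from Miyaoka's inequality \cite{Mi}, but that argument does not extend to singular minimal models. As far as we know, the conjecture was open already for $n=3$.

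Let $\HH^p$ be the space of $L^2$ holomorphic $p$-forms on $Y$, and let $h^p_{(2)}\ge0$ be its von Neumann dimension, which is zero exactly when $\HH^p=0$. By Atiyah's index theorem \cite{At} and Hodge symmetry,
\begin{equation}\label{atiyah}
\chi(X,K_X)=\sum_{p=0}^n(-1)^{n-p}\,h^p_{(2)}.
\end{equation}
Thus the conjecture would follow from a positive answer to the next question.

\smallskip
\noindent\textbf{Question 1.} Let $0<p<n$. Does $\HH^p\ne0$ imply $\gd(X)\le p$?
\smallskip

For $p=1$ the answer is yes, by a theorem of Gromov \cite{Gr89,ABR}. We settle the case $p=2$, in every dimension and for arbitrary fundamental groups.

\begin{theoremintro}\label{thmA}
Let $X$ be a compact K\"ahler manifold of complex dimension $n\ge3$. If its universal cover carries a non-zero $L^2$ holomorphic $2$-form, then $\gd(X)\le2$.
\end{theoremintro}

This gives Koll\'ar's conjecture in dimension three, also for non-projective manifolds.

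\begin{theoremintro}\label{thmB}
Let $X$ be a compact K\"ahler threefold with generically large fundamental group. Then $\HH^p=0$ for $p<3$, and
$$
\chi(X,K_X)=h^3_{(2)}\ge0.
$$
\end{theoremintro}

Both theorems come from a statement about forms of any degree. If $\HH^p\ne0$, let $k\le p$ be the number of independent linear factors that all the forms in $\HH^p$ have in common at a general point (Definition \ref{defD}).

\begin{theoremintro}\label{thmC}
Let $X$ be a compact K\"ahler manifold, $0<p<n$ and $\HH^p\ne0$.
\begin{enumerate}[label=(\roman*)]
\item If $k\le1$, then $\gd(X)\le1$.
\item If $k=p$, then $\gd(X)\le p$.
\end{enumerate}
\end{theoremintro}

The new part is (i). Part (ii) is essentially contained in the work of Gromov, Koll\'ar and Campana on $L^2$ sections \cite{Gr91,Ko95,Ca95}, and we include a direct proof. We do not treat the range $2\le k\le p-1$, so Koll\'ar's conjecture is not settled here for $n\ge4$.

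One step of our proof parallels the obstruction used by Fino and Mainenti \cite[Section 3]{FM} for balanced metrics of Hodge-Riemann type. A form $\eta\wedge\bar\eta$ pairs positively with positive definite forms, even if $\eta$ is not decomposable, and this can be played against Stokes' theorem. In \cite{FM} the form $\eta\wedge\bar\eta$ comes from an exact form, and it rules out a closed positive one. Here the roles are exchanged: $\eta\wedge\bar\eta$ is closed and integrable, and it limits how far the K\"ahler form of $Y$ can be increased by exact forms.

On covering spaces this use of Stokes' theorem goes back to Gromov. In \cite{CX,JZ,DW} the exact forms are supplied by the geometric hypothesis or by a linear representation of $\Gamma$. In general we have no such input, and we cannot appeal to the holomorphic convexity of $Y$, to which a counterexample was recently announced \cite{OA}. We construct the exact forms by solving a Monge-Amp\`ere equation that moves a large volume from infinity into a fixed ball. The comparison of a prescribed volume form with traces is in the spirit of \cite{DP,Ch}, and the equation is a perturbed one, as in \cite{TY}. When $k\le1$, the extra volume can only be absorbed in one complex direction, and in the limit we find a plurisubharmonic function of finite energy. We then compare this function with its translates, as is done for pluriharmonic functions in \cite{ABR,NR}.

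Section \ref{secPrel} fixes the notation and collects the facts we need on $Y$. In Section \ref{secHR} we combine the Hodge-Riemann pairing with the Monge-Amp\`ere equation; its main result is Proposition \ref{propphi}. In Section \ref{secLeaves} we produce compact subvarieties and prove Theorem \ref{thmC}. Theorems \ref{thmA} and \ref{thmB} are deduced in Section \ref{secCons}, which also contains an application to towers of finite covers and some examples.

\section{$L^2$ holomorphic forms and the $\Gamma$-dimension}\label{secPrel}

We denote by $\omega$ both a K\"ahler form on $X$ and its lift to $Y$, and we measure volumes in $Y$ by $\omega^n$. We write $dd^c=i\del\bar\del$ and define $\Delta$ by $\Delta u\;\omega^n=dd^cu\wedge\omega^{n-1}$.

Smoothing the distance from a point $o$ with a $\Gamma$-invariant partition of unity gives a smooth function $h\ge0$ on $Y$ such that $h-d(o,\cdot)$, $dh$ and $dd^ch$ are bounded. Fix a non-increasing smooth function $\chi$ with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. The cut-off functions $\chi_j=\chi(h-j)$ increase to $1$. The forms $dd^c\chi_j$ are uniformly bounded and supported in $\{h\ge j\}$.

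We use the theorem of Campana and Koll\'ar \cite{Ca94,Ko93} in the following form. Outside a countable union of proper analytic subsets, every point of $Y$ lies on a largest compact irreducible analytic subset, whose codimension is $\gd(X)$. This leads to the criterion by which we will bound $\gd(X)$.

\begin{lemma}\label{lemvol}
Let $\Sigma\subsetneq Y$ be an analytic subset and $j<n$. Suppose that the points of a set of positive measure lie on closed complex submanifolds of $Y\setminus\Sigma$ of codimension $j$ and finite volume. Then $\gd(X)\le j$.
\end{lemma}

\begin{proof}
Let $Z$ be such a submanifold. By Bishop's extension theorem \cite{Bi}, $\overline Z$ is an analytic subset of $Y$ of pure codimension $j$, with the same volume. By Lelong's inequality and the compactness of $X$, the volume of $\overline Z$ in a unit ball centred at one of its points has a uniform positive lower bound. Hence $\overline Z$ is compact. A set of positive measure contains very general points, and the claim follows.
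\end{proof}

Every $\eta\in\HH^p$ is an $L^2$ harmonic form on a complete K\"ahler manifold, hence it is closed.

\begin{definition}\label{defD}
Suppose that $\HH^p\neq0$, with $0<p<n$. The space of \emph{common factors} at $y\in Y$ is
$$
D_y\coloneqq\{\xi\in\Lambda^{1,0}_y:\ \xi\wedge\eta(y)=0\ \text{ for all }\eta\in\HH^p\}.
$$
We set $k\coloneqq\min_y\dim D_y$ and $Y^0\coloneqq\{y:\dim D_y=k\}$.
\end{definition}

The set $Y^0$ is the complement of a proper $\Gamma$-invariant analytic subset, and $D$ is a $\Gamma$-invariant holomorphic subbundle of $\Lambda^{1,0}$ over $Y^0$. A non-zero $p$-covector has at most $p$ independent linear factors, so $k\le p$.

We call $\Gamma$ \emph{small} if it has a finite index subgroup isomorphic to $\Z^r$ with $r\le2$. This case is immediate.

\begin{lemma}\label{lemsmall}
If $\Gamma$ is small, then $\gd(X)\le1$.
\end{lemma}

\begin{proof}
Passing to a finite cover, we may assume $\Gamma=\Z^r$. Since $b_1(X)$ is even, $r$ is $0$ or $2$. If $r=0$, then $Y$ is compact. If $r=2$, the Albanese map goes onto an elliptic curve and is an isomorphism on fundamental groups, so it lifts to a proper holomorphic map $Y\to\C$.
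\end{proof}

\begin{remark}\label{rmkGreen}
If $\Gamma$ is not small, the heat kernel of $Y$ is uniformly $O(t^{-3/2})$ as $t\to\infty$, by a theorem of Varopoulos \cite[Ch.~X]{VSC}. We will use two standard consequences.

First, $-\Delta$ has a positive symmetric Green function $G$, and $G(x,y)\to0$ as $d(x,y)\to\infty$. So for every $\delta>0$ there are $r_\delta,C_\delta$ such that
\begin{equation}\label{green}
G(x,y)\le\delta\ \text{ if }d(x,y)\ge r_\delta,\qquad
\int_{B(y,r_\delta)}G(\cdot,y)\,\omega^n\le C_\delta\ \text{ for all }y.
\end{equation}
Second, the completion $\DD$ of $C_c^\infty(Y,\R)$ in the norm $\|du\|_{L^2}$ embeds continuously in $W^{1,2}_{\rm loc}(Y)$.
\end{remark}

\section{The Hodge-Riemann pairing and plurisubharmonic functions}\label{secHR}

We first record the bound that an $L^2$ holomorphic form imposes on deformations of $\omega$ (Lemma \ref{lemStokes}). We then construct deformations with a large volume in a given ball (Lemma \ref{lemMA}). Comparing the two gives Proposition \ref{propphi}.

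\medskip
For $\eta\in\HH^p$, with $0<p<n$, set
$$
T_\eta\coloneqq i^{p^2}\eta\wedge\bar\eta\wedge\omega^{n-p-1}.
$$
This form is closed and integrable. By the pointwise Hodge-Riemann relation in bidegree $(p+1,0)$, there is a constant $c_0=c_0(n,p)>0$ such that
\begin{equation}\label{HR}
i\xi\wedge\bar\xi\wedge T_\eta=c_0\,|\xi\wedge\eta|^2\,\omega^n,\qquad\xi\in\Lambda^{1,0}.
\end{equation}
In particular, $T_\eta$ is semipositive.

\begin{lemma}\label{lemStokes}
Let $v$ be a bounded smooth function on $Y$ with $a\omega+dd^cv\ge0$, for some $a>0$. Then
$$
\int_Y(a\omega+dd^cv)\wedge T_\eta=a\int_Y\omega\wedge T_\eta .
$$
\end{lemma}

\begin{proof}
By Stokes' theorem, $\int\chi_j\,dd^cv\wedge T_\eta=\int v\,dd^c\chi_j\wedge T_\eta$. This tends to $0$, because $T_\eta$ is integrable. We conclude by monotone convergence.
\end{proof}

In the next lemma, $f\colon Y\to[0,1]$ is a smooth function with compact support, and $A\coloneqq\int f\omega^n$. We write $\omega_P\coloneqq\omega+dd^cP$.

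\begin{lemma}\label{lemMA}
Suppose that $\Gamma$ is not small. For every $\lambda\ge1$ there is a bounded smooth function $P=P_\lambda$ with $\omega_P>0$ and
\begin{equation}\label{MA}
\omega_P^n=e^{P/\lambda^2}(1+\lambda f)\,\omega^n,
\end{equation}
such that:
\begin{enumerate}[label=(\roman*)]
\item\label{MA1} $P\le0$, and $P$ tends to $0$ at infinity;
\item\label{MA2} $\int_Y|\Delta P|\,\omega^n\le2A\lambda$;
\item\label{MA3} $\int_E|P|\,\omega^n\le2A\lambda\,(C_\delta+\delta\vol E)$, for every measurable $E\subset Y$ and every $\delta>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\varepsilon=\lambda^{-2}$. On a complete K\"ahler manifold of bounded geometry, the equation $\omega_P^n=e^{\varepsilon P+F}\omega^n$, with $F$ smooth and compactly supported, has a solution with $\omega_P>0$ that is bounded together with all its derivatives \cite[Thm.~4.4]{CY}. This gives \eqref{MA}.

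\ref{MA1} For each $y\in Y$, a suitable $\Gamma$-translate $h_y\ge0$ of $h$ satisfies
$$
|h_y-d(y,\cdot)|\le C,\qquad -C\omega\le dd^ch_y\le C\omega,
$$
with $C$ independent of $y$. Let $0<\tau<1/C$. At a maximum point $x$ of $P-\tau h_y$ we have $\omega_P\le(1+\tau C)\omega$. Hence
$$
P(y)\le P(x)+\tau C\le\tfrac n\varepsilon\log(1+\tau C)+\tau C,
$$
and letting $\tau\to0$ gives $P\le0$.

Now let $x$ be a minimum point of $P+\tau h_y$. Since $P$ is bounded, $d(x,y)$ is bounded independently of $y$. So $f(x)=0$ if $y$ lies outside a compact set depending on $\tau$. At $x$ we have $\omega_P\ge(1-\tau C)\omega$, and for such $y$ we get
$$
P(y)\ge P(x)-\tau C\ge\tfrac n\varepsilon\log(1-\tau C)-\tau C.
$$
As $\tau$ is arbitrary, $P$ tends to $0$ at infinity.

\ref{MA2} We have $\omega_P^n-\omega^n=dd^cP\wedge S$, where $S=\sum_{j=0}^{n-1}\omega_P^j\wedge\omega^{n-1-j}$ is closed and positive. If $-t<0$ is a regular value of $P$, then $\{P<-t\}$ is relatively compact and
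$$
\int_{\{P<-t\}}(\omega_P^n-\omega^n)=\int_{\del\{P<-t\}}d^cP\wedge S\ge0 .
$$
Using \eqref{MA} and letting $t\to0$, we obtain
\begin{equation}\label{deficit}
\int_Y(1-e^{\varepsilon P})\,\omega^n\le A\lambda.
\end{equation}
In particular the bounded function $P$ is integrable. By the arithmetic-geometric mean inequality,
$$
1+\Delta P\ge e^{\varepsilon P/n}\ge e^{\varepsilon P}.
$$
So, by \eqref{deficit}, the negative part of $\Delta P$ has integral at most $A\lambda$. The positive part has the same integral, because $\int\chi_j\Delta P\,\omega^n=\int P\Delta\chi_j\,\omega^n\to0$.

\ref{MA3} The function $\Delta P$ is integrable and has bounded gradient, so it tends to $0$ at infinity. By \eqref{green}, so does its Green potential $G(\Delta P)$. The harmonic function $P+G(\Delta P)$ therefore vanishes, by the maximum principle. It remains to apply \ref{MA2} and the bound $\int_EG(\cdot,y)\,\omega^n\le C_\delta+\delta\vol E$, which follows from \eqref{green}.
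\end{proof}

The volume added by \eqref{MA} and the total mass of $\Delta P$ have the same order $\lambda$. This is what makes the following limit non-trivial and of finite energy.

\begin{proposition}\label{propphi}
Suppose that $\Gamma$ is not small, $\HH^p\ne0$ with $0<p<n$, and $k\le1$. Then there is a non-constant plurisubharmonic function $\phi\colon Y\to[0,1)$ such that:
\begin{enumerate}[label=(\alph*)]
\item\label{phia} $d\phi\in L^2(Y)$;
\item\label{phib} $\vol\{\phi\le t\}<\infty$ for every $t<1$;
\item\label{phic} $\del\phi\wedge\eta=0$ almost everywhere, for every $\eta\in\HH^p$.
\end{enumerate}
In particular, $k=1$.
\end{proposition}

\begin{proof}
In this proof $c,C$ are positive constants independent of $\lambda$. Let $F\subset T^{1,0}Y^0$ be the annihilator of $D$. Choose $\eta_1,\dots,\eta_N\in\HH^p$ whose common factors at some point of $Y^0$ are exactly the elements of $D$. The same is then true on a small closed ball $\overline B\subset Y^0$ around that point. Put $T=\sum_iT_{\eta_i}$. By \eqref{HR}, every semipositive $(1,1)$-form $\beta$ satisfies
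\begin{equation}\label{trF}
\beta\wedge T\ge c\,\tr(\beta|_F)\,\omega^n\quad\text{on }B,
\end{equation}
where traces are taken with respect to $\omega$. Since $F$ has codimension at most one, Hadamard's inequality in an orthonormal basis adapted to $F$ gives
\begin{equation}\label{hadamard}
\beta^n\le\big(\tr(\beta|_F)\big)^{n-1}\,\tr\beta\;\omega^n .
\end{equation}

Apply Lemma \ref{lemMA} with $f=1$ on $B$. By Lemma \ref{lemStokes} and \eqref{trF}, and by Lemma \ref{lemMA}.\ref{MA3},
$$
\int_B\tr(\omega_P|_F)\,\omega^n\le C,\qquad\int_B\frac{|P|}{\lambda^2}\,\omega^n\le\frac C\lambda .
$$
Hence, for large $\lambda$, there is a subset of $B$ with at least half its volume on which $\tr(\omega_P|_F)$ is bounded independently of $\lambda$ and $e^{P/\lambda^2}\ge\frac12$. On this subset \eqref{MA} and \eqref{hadamard} give $\tr\omega_P\ge c\lambda$. Therefore
\begin{equation}\label{lower}
\int_Yf\,\omega_P\wedge\omega^{n-1}\ge c\lambda .
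\end{equation}

The functions $u_\lambda=P_\lambda/\lambda\le0$ satisfy $dd^cu_\lambda\ge-\omega/\lambda$, and they are bounded in $L^1_{\rm loc}$ by Lemma \ref{lemMA}.\ref{MA3}. Along a sequence $\lambda\to\infty$ they converge in $L^1_{\rm loc}$ to a plurisubharmonic function $g\le0$. By \eqref{lower}, $\int f\,dd^cg\wedge\omega^{n-1}\ge c$. So $g$ is not constant, and $g<0$ by the maximum principle. We set $\phi\coloneqq e^{g/2}$, which is plurisubharmonic and is the $L^1_{\rm loc}$ limit of $\phi_\lambda\coloneqq e^{u_\lambda/2}$.

\ref{phia} For $s>0$ the function $(e^{-s}-e^{u_\lambda})_+$ has compact support. Integrating by parts,
$$
\int_{\{u_\lambda<-s\}}e^{u_\lambda}du_\lambda\wedge d^cu_\lambda\wedge\omega^{n-1}
=\int_Y(e^{-s}-e^{u_\lambda})_+\,\Delta u_\lambda\;\omega^n\le2A.
$$
Letting $s\to0$ shows that $d\phi_\lambda$ is bounded in $L^2(Y)$. Hence $d\phi\in L^2(Y)$.

\ref{phib} Let $s>0$ and let $E\subset\{g\le-s\}$ be measurable and relatively compact. Passing to the limit in Lemma \ref{lemMA}.\ref{MA3} gives
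$$
s\vol E\le2A(C_\delta+\delta\vol E).
$$
Taking $\delta=s/(4A)$ bounds $\vol E$ independently of $E$.

\ref{phic} Since $u_\lambda\le0$, we have
$$
\lambda^{-1}\omega+dd^ce^{u_\lambda}\ge e^{u_\lambda}du_\lambda\wedge d^cu_\lambda=4\,i\del\phi_\lambda\wedge\bar\del\phi_\lambda .
$$
For $\eta\in\HH^p$, Lemma \ref{lemStokes} and \eqref{HR} yield
$$
4c_0\int_Y|\del\phi_\lambda\wedge\eta|^2\,\omega^n\le\frac1\lambda\int_Y\omega\wedge T_\eta .
$$
Letting $\lambda\to\infty$ gives $\del\phi\wedge\eta=0$.

Applying \ref{phic} to an orthonormal basis of $\HH^p$, we see that $\del\phi\in D$ almost everywhere. As $\phi$ is not constant, $k\neq0$.
\end{proof}

\section{Compact subvarieties}\label{secLeaves}

In this section we prove Theorem \ref{thmC}. We begin with the case $k=p$ (Proposition \ref{propkp}), from which we recover Gromov's theorem in the form we need. We then show that the function of Proposition \ref{propphi} has a translate with independent differential (Proposition \ref{propindep}). The common level sets of the two functions will provide compact hypersurfaces (Theorem \ref{thmk1}).

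\begin{proposition}\label{propkp}
If $\HH^p\ne0$, with $0<p<n$, and $k=p$, then $\gd(X)\le p$.
\end{proposition}

\begin{proof}
Let $(e_i)$ be an orthonormal basis of $\HH^p$. The Bergman function $\mathcal B=\sum_i|e_i|^2$ is smooth and $\Gamma$-invariant. The curvature of $\Lambda^{p,0}$ is bounded, so there is $C>0$ such that
$$
\Theta\coloneqq C\omega+dd^c\log\mathcal B\ge0,\qquad C\omega+dd^c\log|\eta|^2\ge0\quad(0\neq\eta\in\HH^p).
$$
On the open set $\{\log\mathcal B>-t\}$, the form $\Theta$ agrees with $C\omega+dd^c\max(\log\mathcal B,-t)$. The latter descends to a positive current on $X$ with bounded potential, whose powers \cite{BT} have cohomological mass. Letting $t\to\infty$, we obtain
\begin{equation}\label{massTheta}
\int_{X\setminus\{\mathcal B=0\}}\Theta^j\wedge\omega^{n-j}\le C^j\int_X\omega^n,\qquad0\le j\le n.
\end{equation}

Take $0\ne\eta\in\HH^p$ and an open set $O\subset Y$ with pairwise disjoint translates. The orthogonal projection $\eta_0$ of $\sigma=\one_O\,\eta$ onto $\HH^p$ is non-zero, since $\langle\eta_0,\eta\rangle>0$. The forms $\gamma^*\sigma$, $\gamma\in\Gamma$, are mutually orthogonal. By Bessel's inequality,
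$$
\sum_\gamma|\langle\gamma^*\eta_0,v\rangle|^2\le\|\sigma\|^2\|v\|^2,\qquad v\in\HH^p.
$$
Applying this to the vectors representing evaluation at a point, we get
\begin{equation}\label{bessel}
\sum_\gamma|\gamma^*\eta_0|^2\le\|\sigma\|^2\,\mathcal B .
\end{equation}

Since $k=p$, all the forms in $\HH^p$ take values in the line bundle $\Lambda^pD$ over $Y^0$. So $\eta=f_\eta\eta_0$ for every $\eta\in\HH^p$, with $f_\eta$ meromorphic on $Y$. As $\eta$ and $\eta_0$ are closed, $df_\eta\wedge\eta_0=0$. Hence the maximal number $j$ of generically independent differentials $df_\eta$ is at most $p$. Let $\Phi$ be the map to $\C^j$ given by $j$ functions $f_\eta$ with independent differentials. Outside a proper analytic subset $\Sigma$, the form $\eta_0$ does not vanish, $\Phi$ is a submersion, and every $f_\eta$ is locally a function of $\Phi$.

On $Y\setminus\Sigma$, set
$$
b\coloneqq\frac{\mathcal B}{|\eta_0|^2}=\sum_i|f_{e_i}|^2,\qquad\theta\coloneqq dd^c\log b.
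$$
Then $0\le\theta\le\Theta$. The form $\theta$ is the pull-back of the Fubini-Study form by $(f_{e_i})_i$. The constant $1=f_{\eta_0}$ and the components of $\Phi$ are $\ell^2$-linear combinations of the $f_{e_i}$, so $\ker\theta=\ker d\Phi$. Therefore
$$
b^{-1}\theta^j=\rho\;\Phi^*dV_{\C^j},
$$
where $\rho>0$ is constant on each connected component of each fibre of $\Phi$. By \eqref{bessel} and \eqref{massTheta},
$$
\int_{Y\setminus\Sigma}b^{-1}\theta^j\wedge\omega^{n-j}
\le\int_{X\setminus\{\mathcal B=0\}}\frac{\sum_\gamma|\gamma^*\eta_0|^2}{\mathcal B}\;\Theta^j\wedge\omega^{n-j}<\infty .
$$
By Fubini's theorem, every component of almost every fibre has finite volume. Lemma \ref{lemvol} gives $\gd(X)\le j\le p$.
\end{proof}

\begin{corollary}[Gromov]\label{corGromov}
If $n\ge2$ and $\HH^1\ne0$, then $\gd(X)\le1$.
\end{corollary}

\begin{proof}
By Lemma \ref{lemsmall} we may assume that $\Gamma$ is not small. Then $k=1=p$ by Proposition \ref{propphi}, and Proposition \ref{propkp} applies.
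\end{proof}

We will need two properties of the space $\DD$ of Remark \ref{rmkGreen}.

\begin{lemma}\label{lemD0}
Suppose that $\Gamma$ is not small, and let $u\in\DD$.
\begin{enumerate}[label=(\roman*)]
\item\label{D1} If $a\in W^{1,2}_{\rm loc}$ is non-negative and $da\in L^2$, then $\min(u,a)\in\DD$.
\item\label{D2} If $du=\one_E\,d\rho$, where $E$ is measurable and $\rho$ is subharmonic with $d\rho\in L^2$, then $u\le0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u_m\in C_c^\infty$ converge to $u$ in $\DD$. The functions $\min(u_m,a)$ have compact support and bounded energy, and they converge to $\min(u,a)$ in $L^2_{\rm loc}$. So they converge weakly in $\DD$, which proves \ref{D1}.

In the same way, the non-negative compactly supported Lipschitz functions $(u_m)_+$ converge weakly to $u_+$ in $\DD$. As $\rho$ is subharmonic, $\int\langle d(u_m)_+,d\rho\rangle\,\omega^n\le0$. In the limit,
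$$
\int|du_+|^2\,\omega^n=\int\langle du_+,d\rho\rangle\,\omega^n\le0,
$$
so $u_+=0$.
\end{proof}

The idea of the next proof is that, if all the translates of $\phi$ had parallel differentials, their sublevel sets would be nested. This is incompatible with their volumes.

\begin{proposition}\label{propindep}
Suppose that $\Gamma$ is not small and $\HH^1=0$. Let $\phi\colon Y\to[0,1)$ be a plurisubharmonic function satisfying \ref{phia} and \ref{phib} of Proposition \ref{propphi}. Then there is $\gamma\in\Gamma$ such that $d\phi\wedge d(\phi\circ\gamma)\ne0$ on a set of positive measure.
\end{proposition}

\begin{proof}
Assume that $d\phi\wedge d(\phi\circ\gamma)=0$ almost everywhere, for every $\gamma$. Fix a connected relatively compact open set $U$ whose translates cover $Y$. By upper semicontinuity, $t\coloneqq\sup_U\phi<1$. Since $Y$ has infinite volume, there is a connected compact set $K$ with
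\begin{equation}\label{volK}
\vol K>\vol\{\phi\le t\}.
\end{equation}
Choose $s\in(\sup_K\phi,1)$ such that $\{\phi=s\}$ has measure zero. Let $W$ be the component of the open set $\{\phi<s\}$ containing $K$. It has finite volume, so it has a boundary point $x$, and $\phi(x)\ge s$. Choose $\gamma$ such that $x\in U'\coloneqq\gamma^{-1}U$, and put $\psi\coloneqq\phi\circ\gamma$. Then $\psi\le t$ on $U'$.

For every smooth function $\kappa$ we have $d(\kappa(\phi)\,d\psi)=\kappa'(\phi)\,d\phi\wedge d\psi=0$. By approximation, the $L^2$ form $\one_{\{\phi<s\}}d\psi$ is closed. Since $\HH^1=0$, there are no non-zero $L^2$ harmonic $1$-forms on $Y$. The $L^2$ Hodge decomposition then gives $z\in\DD$ with
$$
dz=-\one_{\{\phi<s\}}\,d\psi .
$$
By Lemma \ref{lemD0}.\ref{D2}, applied to $-z$ and $\psi$, we have $z\ge0$.

The non-negative function $v\coloneqq\min(z,(\phi-s)_+)$ belongs to $\DD$, by Lemma \ref{lemD0}.\ref{D1}. It vanishes on $\{\phi\le s\}$, while $dz=0$ on $\{\phi>s\}$. Hence $dv=\one_E\,d\phi$, with $E=\{s<\phi<s+z\}$. By Lemma \ref{lemD0}.\ref{D2} again, $v=0$. In other words, $z=0$ almost everywhere on $\{\phi>s\}$.

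Thus the function $w\coloneqq\psi+z$ satisfies, almost everywhere,
$$
w\ge\psi\ \text{ on }Y,\qquad w=\psi\ \text{ on }\{\phi>s\},\qquad dw=0\ \text{ on }\{\phi<s\}.
$$
In particular, $w$ is equal to a constant $w_0$ on $W$.

On $U'$, the function $(w-t)_+$ vanishes on $\{\phi>s\}$ and has zero differential on $\{\phi<s\}$. So it is constant on $U'$. The set $U'\cap\{\phi>s\}$ has positive measure. Indeed, otherwise $\phi\le s$ on $U'$, and the maximum principle at $x$ would give $\phi=s$ on $U'$, against the choice of $s$. Hence $w\le t$ on $U'$.

Since $U'$ meets $W$, we get $w_0\le t$. Therefore $\psi\le t$ almost everywhere on $W$, and
$$
\vol K\le\vol\{\psi\le t\}=\vol\{\phi\le t\},
$$
which contradicts \eqref{volK}.
\end{proof}

\begin{theorem}\label{thmk1}
If $\HH^p\ne0$, with $0<p<n$, and $k\le1$, then $\gd(X)\le1$.
\end{theorem}

\begin{proof}
By Lemma \ref{lemsmall} and Corollary \ref{corGromov}, we may assume that $\Gamma$ is not small and $\HH^1=0$. Let $\phi$ be given by Proposition \ref{propphi}, so that $k=1$.

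We first show that $D$ defines a foliation. If $\xi$ is a local holomorphic generator of $D$, then $\del\phi=a\xi$ with $a\in L^2_{\rm loc}$, and
$$
0=\xi\wedge\del(a\xi)=a\,\xi\wedge d\xi .
$$
As $\phi$ is not constant, the Frobenius condition $\xi\wedge d\xi=0$ holds on a set of positive measure. By analyticity it holds on the connected manifold $Y^0$. So $D$ is the conormal bundle of a $\Gamma$-invariant holomorphic foliation of codimension one on $Y^0$.

In a foliated chart, $\phi$ agrees almost everywhere with a subharmonic function of the transverse coordinate. Two plurisubharmonic functions that agree almost everywhere are equal. Hence $\phi$ is constant on every leaf, and so are its translates.

Let $\gamma$ be given by Proposition \ref{propindep}, and put
$$
\Psi\coloneqq(\phi,\phi\circ\gamma)\colon Y\to\R^2,\qquad J\coloneqq|d\phi\wedge d(\phi\circ\gamma)|.
$$
By Proposition \ref{propphi}.\ref{phia} and the Cauchy-Schwarz inequality, $J\in L^1(Y)$. Let $Y^1\subset Y^0$ be the set where $\Psi$ is approximately differentiable. It has full measure, since $\Psi\in W^{1,2}_{\rm loc}$. It is a union of leaves, since in foliated charts $\Psi$ depends only on the transverse coordinate. Moreover, it is a countable union of measurable sets on which $\Psi$ is Lipschitz \cite[3.1.8]{Fe}. So the coarea formula \cite[3.2.11]{Fe} applies. For every Borel set $N\subset\R^2$ it gives, up to a constant factor,
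\begin{equation}\label{coarea}
\int_{Y^1\cap\Psi^{-1}(N)}J\,\omega^n=\int_N\mathsf H^{2n-2}\big(Y^1\cap\Psi^{-1}(q)\big)\,dq ,
\end{equation}
where $\mathsf H^{2n-2}$ is the Hausdorff measure.

Taking $N=\R^2$, we see that the integrand on the right is finite outside a null Borel set $N_0$. Taking $N=N_0$, we see that $\Psi(x)\notin N_0$ for almost every $x$ with $J(x)\ne0$. The leaf through such a point $x\in Y^1$ is contained in $Y^1\cap\Psi^{-1}(\Psi(x))$, so it has finite volume.

A leaf of finite volume contains only finitely many plaques of any relatively compact foliated chart. Hence it is a closed submanifold of $Y^0$. Since $\{J\neq0\}$ has positive measure, Lemma \ref{lemvol} gives $\gd(X)\le1$.
\end{proof}

Theorem \ref{thmk1} and Proposition \ref{propkp} together prove Theorem \ref{thmC}.

\section{Consequences and examples}\label{secCons}

In this section we deduce Theorems \ref{thmA} and \ref{thmB}, apply them to finite covers, and show that the statements are sharp.

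\begin{proof}[Proof of Theorem \ref{thmA}]
For $p=2$ we have $k\le1$ or $k=p$, so Theorem \ref{thmC} covers every case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Since $\gd(X)=3$, the cover $Y$ has infinite volume. An $L^2$ holomorphic function is closed, hence constant, so $\HH^0=0$. We have $\HH^1=0$ by Corollary \ref{corGromov} and $\HH^2=0$ by Theorem \ref{thmA}. The claim follows from \eqref{atiyah}.
\end{proof}

By an argument of Kazhdan \cite{Ka}, the vanishing also controls the growth of Hodge numbers.

\begin{corollary}
Let $X$ be a compact K\"ahler manifold with $\gd(X)\ge3$. Let $\Gamma_m\subset\Gamma$ be a decreasing sequence of normal subgroups of finite index $d_m$ with trivial intersection, and put $X_m=Y/\Gamma_m$. Then $h^{2,0}(X_m)/d_m\to0$. If $n=3$, then moreover $h^{3,0}(X_m)/d_m\to\chi(X,K_X)$.
\end{corollary}

\begin{proof}
Let $p\le2$, so that $\HH^p=0$. The Bergman function of the holomorphic $p$-forms on $X_m$ descends to $X$, where its integral is $h^{p,0}(X_m)/d_m$. Suppose that this does not tend to $0$. Then, along a subsequence, there are holomorphic $p$-forms of unit $L^2$ norm on $X_m$ whose lifts are bounded away from zero at points of a fixed compact subset of $Y$. Every compact subset of $Y$ embeds in $X_m$ for large $m$. So a subsequence of the lifts converges to a non-zero element of $\HH^p$, a contradiction. The last claim follows from $\chi(X_m,K_{X_m})=d_m\,\chi(X,K_X)$.
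\end{proof}

\begin{example}
Let $S$ be a compact smooth quotient of the unit ball of $\C^2$, and let $X=S\times\mathbb P^{n-2}$. The $L^2$ holomorphic $2$-forms on the ball give $\HH^2\ne0$, while $\gd(X)=2$. So the bound in Theorem \ref{thmA} is attained. For $n=3$ we have $\chi(X,K_X)=-\chi(S,\mathcal O_S)<0$. So the hypothesis in Theorem \ref{thmB} cannot be weakened to $\gd(X)\ge2$.
\end{example}

\begin{example}
Theorem \ref{thmA} has no analogue for forms of type $(1,1)$. Let $X$ be the blow-up at a point of a compact ball quotient of dimension $n\ge3$, so that $\gd(X)=n$. A lift to $Y$ of the exceptional divisor is compact and has intersection number $-1$ with any of its lines. Hence its Poincar\'e dual is represented by a non-zero $L^2$ harmonic $(1,1)$-form.
\end{example}

\begin{remark}
For a fourfold with generically large fundamental group, our results reduce \eqref{atiyah} to $\chi(X,K_X)=h^4_{(2)}-h^3_{(2)}$. By Theorem \ref{thmC}, a counterexample to Koll\'ar's conjecture in dimension four would have to carry $L^2$ holomorphic $3$-forms with exactly two common factors. In that case \eqref{hadamard} is no longer available, and we are not able to exclude it.
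\end{remark}

\end{document}
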